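\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.5cm,right=3.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{Mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hnd}{h_{\mathrm{nd}}}

\begin{document}

\title{Growth of periodic points for smooth branched coverings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We show that the periodic points of a $\mathcal C^\infty$ branched covering of the two-sphere of degree $d$, $|d|\geq 2$, grow at exponential rate at least $\log|d|$. This solves Shub's growth rate problem for these maps, and more generally for all $\mathcal C^\infty$ maps whose area growth or length growth is less than $2\log|d|$.
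\end{abstract}

\section{Introduction}

The periodic growth of a map $f$ is the rate
$$p(f)=\limsup_{n\to\infty}\frac1n\log N_n,$$
where $N_n\in\mathbb N\cup\{\infty\}$ is the number of fixed points of $f^n$, counted without multiplicity. For a map of degree $d$ of the two-sphere $S$, the indices of these points add up to $1+d^n$. This does not force $N_n$ to grow: the only periodic points of the degree two branched covering $z\mapsto 2z^2/|z|$ are $0$ and $\infty$.

Smooth maps behave differently. M. Shub and D. Sullivan \cite{SS} proved that a $\mathcal C^1$ map of $S$ with $|d|\geq2$ has infinitely many periodic points. Shub \cite{Shub74,Shub06} asked whether it satisfies the \emph{growth rate inequality}
\begin{equation}\label{shub}
p(f)\geq\log|d|.
\end{equation}
To our knowledge only a linear lower bound is available in general \cite{BB}, even for $\mathcal C^\infty$ branched coverings. The inequality has been proved for maps preserving the foliation by latitudes, by C. Pugh and Shub \cite{PS} and M. Misiurewicz \cite{Mis}, and for maps preserving other singular foliations \cite{GMN1,GMN2}. J. Iglesias, A. Portela, A. Rovella and J. Xavier \cite{IPRX} studied it for branched coverings, and obtained it for those having a suitable completely invariant simply connected region.

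Ergodic theory gives another approach. The topological entropy is at least $\log|d|$ \cite{MP}, and hyperbolic measures produce periodic points at the rate of their entropy \cite{Katok}. This applies for instance to the entropy-expanding maps of J. Buzzi \cite{Buzzi}. But the measures of large entropy may all have a zero Lyapunov exponent, and then entropy alone gives nothing, as the torus map $(\theta,t)\mapsto(2\theta,t+\alpha)$ with $\alpha$ irrational shows. In this paper we prove (\ref{shub}) with no assumption of hyperbolicity or of invariant structure. We use the area growth and the length growth of $f$,
$$a(f)=\limsup_{n\to\infty}\frac1n\log\int_S|\det D_xf^n|\,dx,\qquad
\ell(f)=\limsup_{n\to\infty}\frac1n\log\sup_{\gamma}\length(f^n\circ\gamma),$$
where $\gamma$ runs over the round circles of $S$.

\begin{Mtheorem}
Let $f$ be a $\mathcal C^\infty$ map of the two-sphere of degree $d$ with $|d|\geq2$. If
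$$\min\big(a(f),\ell(f)\big)<2\log|d|,$$
then $p(f)\geq\log|d|$. In particular the growth rate inequality holds for every $\mathcal C^\infty$ branched covering, for every $\mathcal C^\infty$ map whose Jacobian does not change sign, and whenever almost every point has fewer than $d^2$ preimages.
\end{Mtheorem}

We do not settle Shub's question in full: we leave open the maps with $a(f),\ell(f)\geq2\log|d|$, and the class $\mathcal C^1$ (see Remarks \ref{finite} and \ref{open}).

The main step is a new inequality between the degree, the number of periodic points and \emph{half} of the entropy. It is proved in Section 3 and implies, for every $\mathcal C^\infty$ map of the sphere with $|d|\geq 2$,
$$N_n\geq|d|^n-e^{n\htop(f)/2+o(n)}.$$
Its proof is reminiscent of the idea of D. Burguet and G. Liao \cite{BL} that directions which are not expanded can be discarded at subexponential cost, so that entropy is counted on discs of unstable dimension and then controlled by reparametrization. In our setting, a large index can only sit where $Df^n$ is close to the identity. Along such an orbit, a disc which has been reparametrized during a well-chosen half of the period has no unstable direction left, so the other half costs nothing. In the last section, the fake manifolds and nets of \cite{BL} bound the entropy of a measure with one zero exponent by $\ell(f)$ and $a(f)$. The Main Theorem follows by comparing the two estimates.

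\section{Preliminaries}

Throughout, $S$ is the unit sphere of $\R^3$ with its geodesic distance $\dist$, and $f:S\to S$ is a $\mathcal C^\infty$ map of degree $d$ with $|d|\geq2$. We put $A=\max(2,\sup_x\|D_xf\|)$. The letters $c,C$ denote positive constants which do not depend on the time $n$.

We extend $f$ to $\R^3\setminus\{0\}$ by $x\mapsto f(x/|x|)$. For $x\in S$ the derivative of the extension is the matrix $Df(x)=D_xf\circ\Pi_x$, where $\Pi_x$ is the orthogonal projection onto $T_xS$. As $A\geq2$, the chain rule gives on $S$
\begin{equation}\label{crude}
\|Df^j\|\leq A^j,\qquad\|D^2f^j\|\leq CA^{2j},\qquad\|D^3f^j\|\leq CA^{3j}.
\end{equation}

\subsection{Entropy and hyperbolic measures}

Let $d_n(x,y)=\max_{0\leq j\leq n}\dist(f^jx,f^jy)$ and let $B_n(x,\delta)$ be the closed $d_n$-ball of radius $\delta$. A set is $(n,\delta)$-separated if its points are at $d_n$-distance larger than $\delta$ from each other. We write $s(n,\delta,Y)$ for the largest cardinality of such a subset of $Y$. Katok's entropy formula \cite{Katok} has the following consequence. If $\nu$ is ergodic and $h<h(f,\nu)$, then there is $\delta>0$ such that, for all large $n$,
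\begin{equation}\label{katok}
\nu(Y)\geq1/2\ \Longrightarrow\ s(n,\delta,Y)\geq e^{hn}.
\end{equation}

We call an ergodic measure $\nu$ \emph{nondegenerate} if $\log|\det Df|$ is $\nu$-integrable. Its Lyapunov exponents $\lambda_1\geq\lambda_2$ are then finite. By Ruelle's inequality \cite{Ruelle}, $\lambda_1>0$ as soon as $h(f,\nu)>0$. We need the following extension of Katok's theorem to maps with critical points.

\begin{theorem}[\cite{Katok,Chung,Yang}, see also \cite{Gelfert}]\label{closing}
Let $\nu$ be a nondegenerate ergodic measure of a $\mathcal C^2$ map $f$ of a closed manifold. If $\nu$ has positive entropy and no zero Lyapunov exponent, then $p(f)\geq h(f,\nu)$.
\end{theorem}

Let $Y_q=\{x\in S:\ |\det D_xf^q|\geq A^{-12q}\}$. This set is not empty, since $d\neq0$. We define
$$\hnd(f)=\sup_{\delta>0}\ \limsup_{q\to\infty}\frac1q\log s(q,\delta,Y_q)\in[0,\htop(f)].$$

\begin{lemma}\label{measure}
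For every $h<\hnd(f)$ there is a nondegenerate ergodic measure with entropy larger than $h$.
\end{lemma}

\begin{proof}
Choose $h'>h$, $\delta>0$ and, for infinitely many $q$, a $(q,\delta)$-separated set $X_q\subset Y_q$ with at least $e^{h'q}$ points. Let $\mu$ be a limit point of the measures $\mu_q=\frac1{q\,\sharp X_q}\sum_{x\in X_q}\sum_{j<q}\delta_{f^jx}$. It is invariant, and $h(f,\mu)\geq h'$ by Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Walters}. The function $\log|\det Df|$ is upper semicontinuous and its $\mu_q$-integral is at least $-12\log A$. The same is therefore true for $\mu$. Hence almost all ergodic components of $\mu$ are nondegenerate, and a positive proportion of them have entropy larger than $h$.
\end{proof}

\subsection{Fixed point index}

When $N_n$ is finite, the Lefschetz--Hopf formula says that the indices of the fixed points of $f^n$ add up to $1+d^n$. The next fact is classical.

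\begin{lemma}\label{index}
An isolated fixed point $x$ of $f^n$ with $D_xf^n\neq\mathrm{Id}$ has index $-1$, $0$ or $1$.
\end{lemma}

\begin{proof}
In a chart, the index is the local degree of $f^n-\mathrm{id}$, whose derivative at $x$ is not zero. After changes of coordinates in the source and in the target, this map reads $(u,v)\mapsto(u,\varphi(u,v))$. Along the boundary of a small square the first component vanishes exactly twice, so the winding number is at most $1$ in absolute value.
\end{proof}

\subsection{Reparametrization of discs}\label{rep}

Let $Q=[0,1]^2$ and fix an integer $r\geq3$. For a $\mathcal C^r$ map $g$ on $Q$ we put $[g]_r=\max_{1\leq s\leq r}\|D^sg\|_\infty$. Let $C_r$ be the constant of Lemma \ref{app} in the Appendix. We fix an integer $L$ so large that
$$M:=C_r(2A^L)^{2/r}\leq A^{3L/r}.$$
If $\sigma:Q\to S$ satisfies $[\sigma]_r\leq\delta\leq1$, then $D^r(f^L\circ\sigma)=Df^L\cdot D^r\sigma+O(\delta^2)$. So there is $\delta_0>0$ such that
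\begin{equation}\label{small}
[\sigma]_r\leq\delta\leq\delta_0\ \Longrightarrow\ \|D^r(f^L\circ\sigma)\|_\infty\leq2A^L\delta.
\end{equation}
A \emph{$\delta$-chart of order $k$} is a $\mathcal C^r$ map $\sigma:Q\to S$ with $[f^{jL}\circ\sigma]_r\leq\delta$ for $j=0,\dots,k$. We say that a set is covered by charts when it is covered by their images.

The first item below is Yomdin's estimate \cite{Yomdin,Gromov}. The second says that a disc creates almost no entropy at the points where it is not expanded. For curves, estimates of this kind appear in \cite{Bur12,BCS}.

\begin{lemma}\label{charts}
Let $0<\delta\leq\delta_0$.
\begin{itemize}
\item[(i)] Every ball $B_n(z,\delta)$ is covered by at most $CM^k$ $\delta$-charts of order $k=\lfloor n/L\rfloor$, where $C$ depends neither on $z$ nor on $n$.
\item[(ii)] Let $\sigma$ be a $\delta$-chart of order $m$, let $k\geq m$ and $K\geq1$, and put
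$$E=\{t\in Q:\ \|D_t(f^{jL}\circ\sigma)\|\leq K\delta\ \text{ for }j=0,\dots,k\}.$$
Then $\sigma(E)$ is covered by at most $\lceil K\rceil^2M^{2(k-m)}$ $\delta$-charts of order $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\tau$ be a $\delta$-chart of order $j$. By (\ref{small}), Lemma \ref{app} applies to $g=\delta^{-1}f^{(j+1)L}\circ\tau$ with $B=2A^L$. Its item (a) gives the following. For each Euclidean ball of radius $\delta$, the parameters sent into this ball by $f^{(j+1)L}\circ\tau$ are covered by at most $M$ maps $\psi:Q\to Q$ such that $\|D\psi\|\leq1$ and $\tau\circ\psi$ is a $\delta$-chart of order $j+1$. Item (i) follows by induction, starting from a cover of $S$ by $\delta$-charts of order $0$ and using the balls centered at the points $f^{jL}z$.

For (ii), we cut $Q$ into $\lceil K\rceil^2$ squares, which reduces the problem to $K=1$. Suppose that $E$ is covered by maps $\Psi:Q\to Q$ such that $\|D\Psi\|\leq1$ and $\tau=\sigma\circ\Psi$ is a $\delta$-chart of order $j$, with $m\leq j<k$. If $\Psi(u)\in E$, then $\|D_ug\|\leq1$. By Lemma \ref{app}(b), the image of these parameters under $f^{(j+1)L}\circ\tau$ is covered by at most $M$ balls of radius $\delta$. We apply the previous paragraph to each of them. This replaces $\Psi$ by at most $M^2$ maps $\Psi\circ\psi$ with the same properties at order $j+1$.
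\end{proof}

\section{Fixed point index and local complexity}

In this section we bound the part of the Lefschetz number which is not accounted for by distinct periodic points.

\begin{prop}\label{key}
There is an absolute constant $c_0$ such that, for every $r\geq3$ and all large $n$,
$$|1+d^n|\leq N_n+e^{n\hnd(f)/2}A^{c_0n/r}.$$
\end{prop}

Since $\hnd(f)\leq\htop(f)$ and $r$ is arbitrary, we get a bound which is stronger than (\ref{shub}) when the entropy is not too large.

\begin{cor}\label{mult}
We have $N_n\geq|d|^n-e^{n\htop(f)/2+o(n)}$. In particular, if $\htop(f)<2\log|d|$, then $\liminf_nN_n/|d|^n\geq1$.
\end{cor}

The topological entropy is upper semicontinuous in the $\mathcal C^\infty$ topology \cite{Yomdin}. So the last conclusion holds on an open set of maps, which contains all rational maps of degree at least two.

We fix $r$, together with $L$, $M$ and $\delta_0$ as in Subsection \ref{rep}. From now on $n$ is large and $N_n$ is finite, since otherwise there is nothing to prove. We put
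$$q=\lfloor n/2\rfloor,\qquad\vep=A^{-5n},\qquad\Lambda=A^{10n}=\vep^{-2}.$$
Using the Hilbert--Schmidt norm, we define
$$\Phi(x)=|f^nx-x|^2+\|Df^n(x)-\Pi_x\|_{HS}^2,\qquad U_n=\{x\in S:\ \Phi(x)\leq2\vep^2\}.$$
By Lemma \ref{index}, all fixed points of $f^n$ with index of modulus larger than $1$ lie in $\{\Phi=0\}$. We first show that the orbit of a point of $U_n$ is controlled by two times which are at most half a period apart.

\begin{lemma}\label{two}
Let $x\in U_n$.
\begin{itemize}
\item[(i)] $\dist(f^{n+j}x,f^jx)\leq A^{-n}$ for $0\leq j\leq n$.
\item[(ii)] There are integers $0\leq a<n$ and $0\leq b\leq q$ such that $y=f^ax$ belongs to $Y_q$ and
$$|D_yf^iw|\leq4\big(|w|+|D_yf^bw|\big)\qquad\text{for all }w\in T_yS\text{ and }0\leq i\leq n.$$
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) holds because $f^j$ is $A^n$-Lipschitz and $|f^nx-x|\leq2\vep$.

For $v\in T_xS$ put $|v|_j=|D_xf^jv|$. We have $|D_xf^nv-v|\leq2\vep|v|$. Hence, for $0\leq j\leq n$,
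\begin{equation}\label{conorm}
\tfrac12A^{-n}|v|\leq A^{-n}|v|_n\leq|v|_j\leq A^n|v|.
\end{equation}
Moreover $D_xf^{n+j}v=Df^j(f^nx)\,D_xf^nv$. By (\ref{crude}) this vector differs from $D_xf^jv$ by at most $CA^{2n}\vep|v|$, which is negligible with respect to $|v|_j$. Therefore
\begin{equation}\label{periodic}
\tfrac12|v|_j\leq|v|_{n+j}\leq2|v|_j\qquad(0\leq j\leq n).
\end{equation}

Consider the compact set of linear forms $v\mapsto\langle\xi,D_xf^jv\rangle$ on the plane $T_xS$, with $|\xi|\leq1$ and $0\leq j<n$. Choose two of them, $\alpha$ and $\beta$, such that $|\alpha\wedge\beta|$ is maximal, and let $i_1\leq i_2$ be their times. By Cramer's rule every form of the set is a combination of $\alpha$ and $\beta$ with coefficients in $[-1,1]$. So $|v|_j\leq|v|_{i_1}+|v|_{i_2}$ for $j<n$.

If $i_2-i_1\leq q$, we take $a=i_1$ and $b=i_2-i_1$. Otherwise we take $a=i_2$ and $b=n+i_1-i_2\leq q$. In both cases (\ref{periodic}) gives
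$$|v|_j\leq4\big(|v|_a+|v|_{a+b}\big)\qquad(0\leq j<2n).$$
As $D_xf^a$ is invertible, this is the inequality in (ii). Finally (\ref{conorm}) and (\ref{periodic}) give $|D_yf^qw|\geq\frac14A^{-2n}|w|$. Thus $|\det D_yf^q|\geq A^{-4n}/16\geq A^{-12q}$.
\end{proof}

Let $V_n$ be the $A^{-2n}$-neighborhood of $U_n$ in $S$.

\begin{lemma}\label{cover}
The set $V_n$ is covered by the images of at most $e^{n\hnd(f)/2}A^{10n/r}$ maps $\sigma:Q\to S$ which satisfy $[f^j\circ\sigma]_r\leq C$ for $0\leq j\leq n$.
\end{lemma}

\begin{proof}
Put $\delta=\delta_0/(2A^L)$, $m=\lfloor q/L\rfloor$ and $k=\lfloor n/L\rfloor$. The set $Y_q$ is covered by $s(q,\delta,Y_q)$ balls $B_q(z,\delta)$. By Lemma \ref{charts}(i) it is then covered by at most $Cs(q,\delta,Y_q)M^m$ $\delta$-charts of order $m$.

Let $x\in U_n$, let $a,b,y$ be given by Lemma \ref{two}, and write $y=\sigma(t)$ with $\sigma$ one of these charts. We have $\|D_t\sigma\|\leq\delta$. Since $b<(m+1)L$, we also have $\|D_t(f^b\circ\sigma)\|\leq A^L\delta$. Hence
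$$\|D_t(f^i\circ\sigma)\|\leq8A^L\delta\qquad\text{for all }0\leq i\leq n.$$
By Lemma \ref{charts}(ii), the set of all these points $y$ is covered by at most $Cs(q,\delta,Y_q)M^{2k}$ $\delta$-charts of order $k$. The image of such a chart has $d_n$-diameter at most $A^L\delta$.

Suppose that $x,x'\in U_n$ have the same time $a$ and that $y,y'$ lie in the image of the same chart. For $a\leq j\leq n$ we have $f^jx=f^{j-a}y$. For $j<a$, the point $f^jx$ is $A^{-n}$-close to $f^{n+j-a}y$ by Lemma \ref{two}(i). The same holds for $x'$, so $d_n(x,x')\leq A^L\delta+2A^{-n}$. Every point of $V_n$ is at $d_n$-distance at most $A^{-n}$ from $U_n$. Consequently $V_n$ is covered by at most $Cn\,s(q,\delta,Y_q)M^{2k}$ balls $B_n(z,\delta_0)$.

By Lemma \ref{charts}(i) again, $V_n$ is covered by at most $Cn\,s(q,\delta,Y_q)M^{3k}$ $\delta_0$-charts of order $k$. They satisfy the required bounds. We conclude because $M^{3k}\leq A^{9n/r}$ and $s(q,\delta,Y_q)\leq e^{n\hnd(f)/2+o(n)}$.
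\end{proof}

We now express the index as the degree of a planar map. As $f^n$ does not have degree one, there is a point $o$ with $f^no=-o$. Let $e_1,e_2$ be the coordinate vector fields of the stereographic projection from $o$. They extend smoothly to $S$ and are orthogonal, with $|e_i(x)|=\frac12|x-o|^2$. Their derivatives have bounds independent of $o$. We put
$$G(x)=f^nx-x,\qquad F=(F_1,F_2),\qquad F_i(x)=\langle f^nx,e_i(x)\rangle=\langle G(x),e_i(x)\rangle.$$
The map $G$ is $2A^n$-Lipschitz and $|G(o)|=2$. So on $U_n$ we have $\dist(x,o)\geq A^{-n}/2$, and also $|\Pi_xG(x)|\geq|G(x)|/2$. It follows that
\begin{equation}\label{frame}
|e_i|\geq cA^{-2n}\quad\text{and}\quad|F|\geq cA^{-2n}|G|\qquad\text{on }U_n.
\end{equation}
Thus the zeros of $F$ in $U_n$ are the fixed points of $f^n$ in $U_n$, and their indices are the local degrees of $F$. By (\ref{crude}), the $\mathcal C^2$ norms of $F$ and $\Phi$ are at most $CA^{4n}$, hence at most $\Lambda$.

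The next lemma counts nondegenerate solutions. Semi-algebraic tools were used in a similar way by Burguet \cite{Bur20} to count hyperbolic periodic points.

\begin{lemma}\label{count}
Let $\Psi:S\to\R^2$ be either $F$ or $(\langle F,u\rangle,\Phi)$, where $u\in\R^2$ is a unit vector. For every $w\in\R^2$, the number $N$ of points $x\in U_n$ with $\Psi(x)=w$ and $|\det D_x\Psi|\geq\Lambda^{-66}$ is at most $e^{n\hnd(f)/2}A^{c_1n/r}$, where $c_1$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $\Lambda_1=\Lambda^{66}$. At such a point $x$ we have $\|(D_x\Psi)^{-1}\|\leq\Lambda_1^2$, and the $\mathcal C^2$ norm of $\Psi$ is at most $\Lambda_1$. By the inverse function theorem, $\Psi$ is injective on the ball of radius $2c\Lambda_1^{-3}$ at $x$. Moreover the image of the ball of radius $c\Lambda_1^{-3}$ contains the disc of radius $\Lambda_1^{-6}$ at $w$. These smaller balls are pairwise disjoint and lie in $V_n$. So every point of this disc has at least $N$ preimages in $V_n$.

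Let $\sigma$ be one of the maps of Lemma \ref{cover}. The matrix $Df^n\circ\sigma$ is the product of the $n$ matrices $Df\circ f^j\circ\sigma$. Each of them has norm at most $A$ and $\mathcal C^r$ norm at most $C$. By the Leibniz rule $Df^n\circ\sigma$ has $\mathcal C^r$ norm at most $Cn^rA^n$, and therefore $[\Psi\circ\sigma]_r\leq A^{3n}\leq\Lambda_1$.

We apply Lemma \ref{app}(a) to $g=\Lambda_1^6(\Psi\circ\sigma-w)$ with $B=\Lambda_1^7$. The preimage of the unit disc is covered by at most $C_r\Lambda_1^{14/r}$ maps $\psi$, and each $g\circ\psi$ has Jacobian at most $1$. Taken over all $\sigma$ and $\psi$, the maps $g\circ\psi$ cover the unit disc at least $N$ times. The area formula gives
$$\pi N\leq C_r\Lambda_1^{14/r}\,e^{n\hnd(f)/2}A^{10n/r}.\qedhere$$
\end{proof}

We have no lower bound for $|F|$ on the level sets of $\Phi$. However $F$ has rank at least one at the points of these level sets where it is very small. This is enough to choose the parameters with quantitative transversality.

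\begin{lemma}\label{trans}
There are $s\in[\vep^2,2\vep^2]$ and $v\in\R^2\setminus\{0\}$ with the following properties, where $\Gamma=\{\Phi=s\}$ and $u$ is a unit vector orthogonal to $v$:
\begin{itemize}
\item[(i)] $s$ is a regular value of $\Phi$, and $F(\Gamma)$ contains neither $0$ nor $v$;
\item[(ii)] $|\det D_xF|\geq\Lambda^{-66}$ whenever $F(x)=v$;
\item[(iii)] $|\det D_x(\langle F,u\rangle,\Phi)|\geq\Lambda^{-66}$ whenever $x\in\Gamma$ and $F(x)$ lies in the segment $[0,v]$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\rho=\Lambda^{-11}$. We choose $s$ uniformly in $[\vep^2,2\vep^2]$ and, independently, $v$ uniformly in the disc of radius $\rho^2$ centered at $0$.

Item (i) holds almost surely. Indeed Sard's theorem applies to $\Phi$, the map $F$ has finitely many zeros in $U_n$, and $F(\Gamma)$ has zero area when $s$ is regular. The image under $F$ of $\{|\det DF|<\rho^6\}$ has area at most $4\pi\rho^6$. So (ii) fails with probability at most $4\rho^2$.

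We turn to (iii). The points it involves belong to
$$E=\{x\in S:\ \vep^2\leq\Phi(x)\leq2\vep^2,\ |F(x)|\leq\rho^2\}.$$
We first check that
\begin{equation}\label{rank}
\max\big(\|D_xF_1\|,\|D_xF_2\|\big)\geq\Lambda^{-1}\qquad\text{for all }x\in E.
\end{equation}
By (\ref{frame}) we have $|G(x)|\leq\Lambda^{-2}$. Hence $D_xG:T_xS\to\R^3$ has Hilbert--Schmidt norm at least $\vep/2$. For $\xi\in T_xS$, the identity $\langle f^nx,D_xf^n\xi\rangle=0$ reads
$$\langle x,D_xG\,\xi\rangle=-\langle G(x),\xi+D_xG\,\xi\rangle.$$
So the normal part of $D_xG$ is $O(\Lambda^{-2})$, and its tangential part has norm at least $c\vep$. Since $D_xF_i\,\xi=\langle D_xG\,\xi,e_i\rangle+\langle G,D_xe_i\,\xi\rangle$, the left side of (\ref{rank}) is at least $cA^{-2n}\vep-C\Lambda^{-2}\geq\Lambda^{-1}$.

Let $X$ be a maximal $\rho$-separated subset of $E$. We claim that
\begin{equation}\label{net}
\sharp X\leq C\Lambda^4/\rho.
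\end{equation}
Cover $E$ by at most $C\Lambda^4$ discs of radius $c\Lambda^{-2}$ centered on $E$, and use normal coordinates in each doubled disc. If $c$ is small, then by (\ref{rank}) some $F_i$ has derivative at least $1/(2\Lambda)$ in a fixed direction on the whole doubled disc. On the $\rho$-neighborhood of $E$ we have $|F_i|\leq2\Lambda\rho$. So this neighborhood meets each line of that direction in a set of length at most $8\Lambda^2\rho$, and its area in the doubled disc is at most $C\rho$. Its total area is at most $C\Lambda^4\rho$, which proves (\ref{net}).

Fix $x_0\in X$ and let $w=\big(\det D_{x_0}(F_1,\Phi),\det D_{x_0}(F_2,\Phi)\big)\in\R^2$. Take $i$ with $\|D_{x_0}F_i\|\geq\Lambda^{-1}$. Let $x=\exp_{x_0}\xi$ be a point of $E$ with $|\xi|\leq\rho$, and write $\xi=\xi'+\xi''$ with $\xi'$ in the kernel of $D_{x_0}F_i$ and $\xi''$ orthogonal to it. Taylor's formula gives $|D_{x_0}F_i\,\xi|\leq3\Lambda\rho^2$, so $|\xi''|\leq3\Lambda^2\rho^2$. On the other hand
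$$|D_{x_0}\Phi\,\xi'|=\frac{|w_i|\,|\xi'|}{\|D_{x_0}F_i\|}\leq\Lambda|w|\rho.$$
Hence $|\Phi(x)-\Phi(x_0)|\leq C\Lambda^3\rho(|w|+\rho)$. Moreover $\det D_x(\langle F,u\rangle,\Phi)=\langle w,u\rangle+O(\Lambda^2\rho)$. If (iii) fails at such a point $x$, then
$$|s-\Phi(x_0)|\leq C\Lambda^3\rho(|w|+\rho)\qquad\text{and}\qquad|\langle w,u\rangle|\leq C\Lambda^2\rho.$$
These two events are independent, and $s$ ranges over an interval of length $\Lambda^{-1}$. The probability that both occur is at most
$$C\Lambda^4\rho(|w|+\rho)\min\big(1,\Lambda^2\rho/|w|\big)\leq C\Lambda^6\rho^2.$$
By (\ref{net}), item (iii) fails with probability at most $C\Lambda^{10}\rho=C\Lambda^{-1}$. Thus the three items hold together with positive probability.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $s,v,u$ be given by Lemma \ref{trans}. The set $U=\{\Phi\leq s\}\subset U_n$ is a compact surface with boundary $\Gamma$. The fixed points of $f^n$ outside $U$ satisfy $D_xf^n\neq\mathrm{Id}$. The indices of those inside $U$ add up to $\deg(F,U,0)$. By the Lefschetz--Hopf formula and Lemma \ref{index},
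$$|1+d^n|\leq N_n+|\deg(F,U,0)|.$$

By Lemma \ref{trans}(iii), the closed curves $F|_\Gamma$ are transverse to the segment $[0,v]$. Up to sign, their algebraic intersection number with this segment is $\deg(F,U,0)-\deg(F,U,v)$. Using also Lemma \ref{trans}(ii), we get
$$|\deg(F,U,0)|\leq\sharp\{x\in U:\ F(x)=v\}+\sharp\{x\in\Gamma:\ F(x)\in[0,v]\}.$$
The first set consists of solutions of $F=v$, and the second of solutions of $(\langle F,u\rangle,\Phi)=(0,s)$. In both cases the Jacobian is at least $\Lambda^{-66}$ in absolute value. Lemma \ref{count} then gives the proposition with $c_0=c_1+1$.
\end{proof}

\section{Proof of the Main Theorem}

Proposition \ref{key} shows that a map with few periodic points has a nondegenerate measure of entropy close to $2\log|d|$ or larger. By Theorem \ref{closing} this measure has a zero exponent. We bound its entropy as in \cite[Proposition 2]{BL}, by following the neutral direction at a subexponential scale. The bound by $a(f)$ is a form of Newhouse's inequality \cite{Newhouse}. Since our maps have critical points, we give the proof of both bounds.

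\begin{prop}\label{neutral}
Let $\nu$ be a nondegenerate ergodic measure with positive entropy and $\lambda_2=0$. Then $h(f,\nu)\leq\min\big(a(f),\ell(f)\big)$.
\end{prop}

\begin{proof}
We have $\lambda_1>0$. For $\nu$-almost every $x$, all the maps $D_xf^j$ are invertible and $\frac1j\log|\det D_xf^j|\to\lambda_1$. By Oseledets' theorem there are also unit vectors $e^c,e^u\in T_xS$ with exponents $0$ and $\lambda_1$. Let $E_j^c,E_j^u$ be the lines spanned by their images under $D_xf^j$, and let $P_j^c,P_j^u$ be the projections of this splitting. Uniformly in $0\leq j\leq n$, the quantities
$$\log|D_xf^je^c|,\qquad\log|D_xf^je^u|-j\lambda_1,\qquad\log\sin\angle(E_j^c,E_j^u)$$
are $o(n)$. For the last one this follows from the first two and from the growth of the determinant.

Put $T_{j,i}=D_xf^j\circ(D_xf^i)^{-1}$ and fix $\eta>0$. For all large $n$ there is a set $Z_n$ with $\nu(Z_n)\geq1/2$ on which
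\begin{equation}\label{tempered}
\|T_{j,i}P_i^c\|\leq e^{\eta n}\quad(0\leq i,j\leq n),\qquad\|T_{j,i}P_i^u\|\leq e^{\eta n}\quad(0\leq j\leq i\leq n).
\end{equation}

Let $x\in Z_n$ and $\rho=e^{-2\eta n}$. In exponential coordinates at $f^jx$ and $f^{j+1}x$, the map $f$ reads $z\mapsto T_{j+1,j}z+R_j(z)$. Here $R_j(0)=0$ and $R_j$ is $C\rho$-Lipschitz on the ball of radius $\rho$. For $|\xi|\leq e^{-4\eta n}$, consider the following two systems of equations for $(z_j)_{0\leq j\leq n}$:
\begin{align}
z_j&=T_{j,n}\xi-\sum_{j\leq i<n}T_{j,i+1}R_i(z_i),&&\xi\in T_{f^nx}S,\label{back}\\
z_j&=T_{j,0}\xi+\sum_{0\leq i<j}T_{j,i+1}P_{i+1}^cR_i(z_i)-\sum_{j\leq i<n}T_{j,i+1}P_{i+1}^uR_i(z_i),&&\xi\in E_0^c.\label{fake}
\end{align}
By (\ref{tempered}), the first terms have norm at most $2e^{-3\eta n}\leq\rho/2$. The sums vanish at $0$ and are $Cne^{-\eta n}$-Lipschitz on $\{\max_j|z_j|\leq\rho\}$. So each system has a unique solution in this set, and it depends continuously on $\xi$. In both cases $z_{j+1}=T_{j+1,j}z_j+R_j(z_j)$, so the solution is the orbit of a point of $B_n(x,\rho)$.

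In (\ref{back}) we have $z_n=\xi$. Hence $f^nB_n(x,\rho)$ contains the ball of radius $e^{-4\eta n}$ at $f^nx$. In (\ref{fake}) we have $P_0^cz_0=\xi$. Hence $B_n(x,\rho)$ contains a curve of diameter at least $ce^{-5\eta n}$, which plays the role of a fake center manifold.

Let $0<h<h(f,\nu)$. By (\ref{katok}) there are $\delta>0$ and, for all large $n$, an $(n,\delta)$-separated set $X\subset Z_n$ with at least $e^{hn}$ points. The balls $B_n(x,\rho)$, $x\in X$, are at $d_n$-distance larger than $\delta/2$ from each other. In particular they are disjoint, so
$$\int_S|\det D_xf^n|\,dx\geq ce^{(h-8\eta)n}.$$
This gives $a(f)\geq h-8\eta$.

Next consider the net of circles cut on $S$ by the planes on which one of the three coordinates is a multiple of $e^{-6\eta n}$. There are at most $Ce^{6\eta n}$ of them, and each fake center manifold meets one. So some circle $\gamma$ contains an $(n,\delta/2)$-separated set with at least $ce^{(h-6\eta)n}$ points. The arc between two consecutive points of this set reaches length $\delta/2$ at some time $j\leq n$. Therefore
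$$\sum_{j=0}^n\length(f^j\circ\gamma)\geq\frac\delta2\big(ce^{(h-6\eta)n}-1\big).$$
For $6\eta<h$ this gives $\ell(f)\geq h-6\eta$. We conclude by letting $\eta\to0$ and $h\to h(f,\nu)$.
\end{proof}

The next statement describes all possible $\mathcal C^\infty$ counterexamples to (\ref{shub}).

\begin{prop}\label{dich}
If $p(f)<\log|d|$, then for every $h<2\log|d|$ there is a nondegenerate ergodic measure with entropy larger than $h$ and exponents $\lambda_1>\lambda_2=0$.
\end{prop}

\begin{proof}
For large $n$ we have $N_n\leq|d|^n/2$. Proposition \ref{key} then gives
$$\log|d|\leq\frac{\hnd(f)}2+\frac{c_0\log A}r\qquad\text{for every }r\geq3.$$
Hence $\hnd(f)\geq2\log|d|$. We may assume that $h>\log|d|$. By Lemma \ref{measure} there is a nondegenerate ergodic measure $\nu$ with $h(f,\nu)>h$, and it satisfies $\lambda_1>0$. If $\lambda_2\neq0$, then Theorem \ref{closing} gives $p(f)>\log|d|$, a contradiction.
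\end{proof}

\begin{proof}[Proof of the Main Theorem]
If $p(f)<\log|d|$, then Propositions \ref{neutral} and \ref{dich} give $\min(a(f),\ell(f))\geq2\log|d|$. This proves the first assertion.

Suppose now that almost every point has at most $k$ preimages. By the area formula,
$$\int_S(\varphi\circ f)\,|\det Df|\leq k\int_S\varphi$$
for every continuous function $\varphi\geq0$. By induction $\int_S|\det Df^n|\leq4\pi k^n$, so $a(f)\leq\log k$. This is less than $2\log|d|$ when $k<d^2$. For a branched covering, and for a map whose Jacobian does not change sign, almost every point has exactly $|d|$ preimages, and $|d|<d^2$.
\end{proof}

\begin{remark}\label{finite}
For a given $r\geq3$, the proof of Proposition \ref{key} uses only $r+1$ derivatives of $f$, and the other steps use two. So the growth rate inequality also holds for every $\mathcal C^{r+1}$ branched covering with $r\log|d|>2c_0\log A$.
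\end{remark}

\begin{remark}\label{open}
The threshold $2\log|d|$ comes from Lemma \ref{two}, where the shorter of the two arcs between the times $i_1$ and $i_2$ may last half a period. By Proposition \ref{dich}, Shub's problem in class $\mathcal C^\infty$ is reduced to the maps which have measures with one zero exponent and entropy close to $2\log|d|$ or larger. We do not know how to treat these maps.
\end{remark}

\appendix
\section{}

We prove here the two estimates on $\mathcal C^r$ maps used above. Both are due to Y. Yomdin \cite{Yomdin83,Yomdin}. We deduce them from the Yomdin--Gromov algebraic lemma \cite{Gromov,Bur08}, which reads as follows. Let $X\subset[-1,1]^m$ be a compact semi-algebraic set of dimension at most two, defined by at most $D$ polynomial inequalities of degree at most $D$. Then $X$ is the union of the images of at most $C(r,m,D)$ maps $\phi:Q\to X$ of class $\mathcal C^r$ with $[\phi]_r\leq1$.

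By the Fa\`a di Bruno formula there is $\kappa_r\in(0,1]$ such that $[g\circ\psi]_r\leq[g]_r$ for every $g$ and every $\psi:Q\to Q$ with $[\psi]_r\leq\kappa_r$.

\begin{lemma}\label{app}
For every $r\geq2$ there is a constant $C_r$ with the following property. Let $g:Q\to\R^k$, $k\leq3$, be a $\mathcal C^r$ map with $\|D^rg\|_\infty\leq B$, where $B\geq1$.
\begin{itemize}
\item[(a)] The preimage under $g$ of any closed unit ball is covered by the images of at most $C_rB^{2/r}$ maps $\psi:Q\to Q$ with $[\psi]_r\leq\kappa_r$ and $[g\circ\psi]_r\leq1$.
\item[(b)] The set $g(\{t\in Q:\ \|D_tg\|\leq1\})$ is covered by at most $C_rB^{2/r}$ closed unit balls.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof the constants $C$ depend only on $r$. Cut $Q$ into at most $4B^{2/r}$ squares of side at most $B^{-1/r}$, and rescale each of them to $Q$. This does not increase the first derivative, so it is enough to treat the case $B=1$. Then $g=P+R$, where $P$ is a polynomial map of degree less than $r$ and the derivatives of $R$ of orders $0$ to $r$ are bounded by $C$.

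(a) Let $z$ be the center of the ball. Its preimage under $g$ is contained in $\{|P-z|\leq C\}$. We apply the algebraic lemma to the graph of $(P-z)/C$ over this set. It gives a bounded number of maps $\psi$ covering the set, with $[\psi]_r\leq1$ and $[P\circ\psi]_r\leq C$. Then $[g\circ\psi]_r\leq C$. One more subdivision of $Q$ into a bounded number of squares gives the required bounds.

(b) The set $\{\|Dg\|\leq1\}$ is contained in the semi-algebraic set $X=\{t\in Q:\ \|D_tP\|_{HS}^2\leq C\}$. By the algebraic lemma, $X$ is covered by a bounded number of maps $\phi:Q\to X$ with $\|D\phi\|\leq1$. As $\|Dg\|\leq C$ on $X$, each set $g(\phi(Q))$ has bounded diameter.
\end{proof}

\end{document}
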